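# Tight Exponential Strong Converse for Quantum Source Coding with Side Information and Interaction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study source coding between two terminals that hold quantum side information, share entanglement, and exchange rate-limited quantum messages. We determine the strong converse exponent, at all rates and for any number of rounds, for two classes of problems: converting one pure state into another, and producing an output at one terminal that passes a given test. The first class contains quantum state redistribution, whose exponent had been open. In that case the answer is a single-letter Rényi conditional mutual information, which interpolates between the conditional mutual information and the negative logarithm of the fidelity of recovery. Our characterization rests on an operator version of the soft Markov constraint, which governs the exponent of the Wyner–Ahlswede–Körner problem. As an application, we prove a strong direct product theorem for the bounded-round entanglement-assisted communication complexity of arbitrary relations.

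## I. Introduction

A strong converse says that a code operating below the optimal rate succeeds with vanishing probability. The strong converse exponent measures how fast that probability vanishes. For source coding problems with an auxiliary random variable, it was found only recently. Takeuchi and Watanabe [1] obtained it for the Wyner–Ahlswede–Körner (WAK) problem, and Watanabe [2] for the Wyner–Ziv problem. Their formulas allow the auxiliary variable to violate its Markov chain, and charge for the violation.

This paper carries that principle to quantum sources and interactive protocols. The basic example is *state redistribution*, which is quantum source coding with side information at both terminals. Alice holds $AC$ and Bob holds $B$ of a pure state on $ABCR$, and $C$ must be moved to Bob. With free entanglement, the optimal qubit rate is $\frac12 I(C\wedge R|B)$ [3].

The classical converse conditions the source on the event of correct decoding. This step has no direct quantum counterpart, because a quantum protocol consumes its input. Both the formula and its proof therefore have to take a different form.

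### A. Related Work

The exponent of point-to-point channel coding is due to Arimoto [4] and to Dueck and Körner [5]. Oohama [6] introduced the soft Markov constraint to bound multi-terminal exponents, and Tyagi and Watanabe [7] combined it with a change of measure. The insight that the constraint is part of the exact exponent comes from [1].

For state redistribution, strong converses were proved by Berta, Christandl and Touchette [8] and by Leditzky, Wilde and Datta [9]. The exact exponent is posed as an open question in [10]. Exact exponents are known for related problems, including decoupling [11] and the entanglement cost of state merging [12]. Rényi versions of the conditional mutual information have been proposed in [13], [14].

A strong direct product theorem for bounded-round classical communication was proved in [15]. For quantum protocols, Touchette [16] proved a bounded-round direct *sum* theorem. Direct product theorems are known for one-way protocols [17] (see also [18]), and in terms of particular lower bound methods [19], [20]. To our knowledge, the bounded-round case for general relations was open.

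We borrow several ideas from operator space theory. Cooney, Junge, Palazuelos and Pérez-García [21] expressed pure state conversion by tensor norms when communication is absent, or one-way and unlimited. The norms $N_\theta$ below are Pisier's [22]. Our converse is modeled on Pietsch-type factorization and the Fubini property of vector-valued Schatten classes [23]. The combination of Gaussian matrices and embezzling states follows Regev and Vidick's proof [24] of the operator space Grothendieck inequality of Pisier–Shlyakhtenko and Haagerup–Musat.

### B. Main Contribution

First, we characterize the exponent by a quantity that involves one copy of the source (Theorem 1). The converse holds at every block length with no prefactor. Its main step is an exact multiplicativity theorem for interactive protocols whose direction of communication has been softened.

Second, for state redistribution we reduce the exponent to an optimization over four states on the given systems, with no auxiliary system (Theorem 2).

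Finally, we derive a strong direct product theorem whose constants do not depend on the input or output sizes (Theorem 10).

### C. Paper Organization

Section II defines the problems, and Section III states the main results. Section IV compares them with a bound of [9]. Section V contains the proofs, Section VI gives the application, and Section VII concludes.

## II. Preliminaries

### A. Notations

Hilbert spaces are finite-dimensional and have fixed orthonormal bases. A state is a positive semidefinite operator of trace one, and $\psi_R$ denotes the marginal of a vector $\psi$ on $R$. We write $\|\cdot\|$ for the operator norm or the norm of a vector, and $\|\cdot\|_p$ for the Schatten norm. We use the convention $X^0=I$ and omit identity factors. The maximally entangled vector is $\Omega_d=d^{-1/2}\sum_{i=1}^d|ii\rangle$. The Rényi entropy is $H_\alpha$. Logarithms have base $2$.

### B. Two-Terminal Problems

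A problem $\mathcal P=(\psi,\Lambda)$ consists of a unit vector $\psi\in A\otimes B\otimes R$ and a test $0\le\Lambda\le I$ on $A'\otimes B'\otimes R$. Alice receives $A$ and outputs $A'$. Bob receives $B$ and outputs $B'$. Neither has access to the reference $R$. We consider two classes.

- In a **conversion problem**, $\Lambda=|\varphi\rangle\langle\varphi|$ for a unit vector $\varphi$.
- In a **decoding problem**, $A'$ is trivial and $\Lambda$ is arbitrary.

State redistribution is the conversion problem with $\varphi=\psi$, inputs $AC$ and $B$, and outputs $A$ and $BC$. Computing a relation $f\subseteq\mathcal X\times\mathcal Y\times\mathcal Z$ of a classical source $P_{XY}$ at Bob's terminal is the decoding problem
$$\psi=\sum_{x,y}\sqrt{P_{XY}(x,y)}\,|x\rangle|y\rangle|xy\rangle,\qquad \Lambda=\sum_{(x,y,z)\in f}|z\rangle\langle z|\otimes|xy\rangle\langle xy| .$$
Each class is closed under tensor products. We assume $\operatorname{tr}\Lambda(I\otimes\psi_R)>0$, since otherwise no protocol ever passes the test.

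Fix a number of rounds $r$ and the sender of each round. In a protocol, the terminals share an arbitrary entangled state independent of the source and apply arbitrary local channels. In round $j$, the sender transmits a system of dimension $m_j$. The correct probability $P_{\rm c}$ is the expectation of the test in the final state.

For $Q\in[0,\infty)^r$, let $P_{\rm c}^{(n)}(Q)$ be the supremum of $P_{\rm c}$ over protocols for $\mathcal P^{\otimes n}$ with $m_j\le2^{nQ_j}$. The strong converse exponent is
$$G(Q|\mathcal P)=\lim_{n\to\infty}-\frac1n\log P^{(n)}_{\rm c}(Q).$$
The existence of the limit is part of Theorem 1.

## III. Main Result

A *family* $a=(a_k)_{k\in K}$ is a finite collection of operators between two fixed spaces. Put $\Phi_a(X)=\sum_ka_kXa_k^*$ and $\Phi_a^*(Y)=\sum_ka_k^*Ya_k$. For $\theta\in[0,1]$, define
$$N_\theta(a)^2=\max_{\rho,\sigma\ \text{states}}\operatorname{tr}\big[\sigma^\theta\,\Phi_a(\rho^{1-\theta})\big]. \tag{1}$$
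In particular, $N_0(a)^2=\|\sum_k a_k^*a_k\|$ and $N_1(a)^2=\|\sum_k a_ka_k^*\|$.

A **$\theta$-step** is an operator
$$T=\sum_ka_k\otimes b_k,\qquad N_\theta(a)\le1,\quad N_{1-\theta}(b)\le1,$$
where $a$ acts at the sender and $b$ at the receiver. In a $0$-step, the sender emits the index $k$ as a message of unlimited size, and the receiver absorbs it. In a $1$-step, the message travels in the wrong direction. Intermediate values of $\theta$ soften the direction of communication.

For $\theta\in(0,1)^r$, set
$$\nu_\theta(\mathcal P)=\sup\big\|\Lambda^{1/2}\,T_r\cdots T_1\psi\big\|, \tag{2}$$
where $T_j$ is a $\theta_j$-step with the sender of round $j$. The intermediate spaces are arbitrary. The final spaces are $A'\otimes E_A$ and $B'\otimes E_B$, with arbitrary discarded systems $E_A,E_B$. Define
$$F(Q|\mathcal P)=\sup_{\theta\in(0,1)^r}\Big\{-2\log\nu_\theta(\mathcal P)-2\sum_{j=1}^r\theta_jQ_j\Big\}. \tag{3}$$

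**Theorem 1.** *For every conversion or decoding problem $\mathcal P$ and every $Q\in[0,\infty)^r$,*
$$G(Q|\mathcal P)=F(Q|\mathcal P).$$
*Moreover, $P_{\rm c}^{(n)}(Q)\le2^{-nF(Q|\mathcal P)}$ for every $n$.*

The proof is in Section V. Since the converse has no prefactor, the theorem also covers protocols whose number of rounds grows with $n$. Under a constraint on the total rate alone, the exponent is the infimum of (3) over the number of rounds, their senders, and the division of the rate.

### A. Relation to the Soft Markov Constraint

Consider one round with a classical source. For channels $p(u|x)$ and $q(u|y)$, the families
$$a_u=\sum_xp(u|x)^{(1-\theta)/2}|x,u\rangle\langle x|,\qquad b_u=\sum_yq(u|y)^{\theta/2}|y,u\rangle\langle y|$$
form a $\theta$-step, by Lemma 5(c) with diagonal weights. Let $\mathcal S$ be the set of triples $(u,x,y)$ on which a given decoder $z(u,y)$ is correct. The squared norm in (2) is then $\sum_{\mathcal S}P_{XY}\,p^{1-\theta}q^\theta$. By the Gibbs variational formula, the negative logarithm of its maximum over $p,q$ equals
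$$\min_{P_{\tilde U\tilde X\tilde Y}(\mathcal S)=1}\Big\{D(P_{\tilde X\tilde Y}\|P_{XY})+I(\tilde U\wedge\tilde Y|\tilde X)+\theta\big(I(\tilde U\wedge\tilde X)-I(\tilde U\wedge\tilde Y)\big)\Big\}. \tag{4}$$
The second term is the soft Markov constraint of [1], [2], and the third is the rate term with multiplier $\theta$. Thus (2) is an operator version of their formulas, written in Arimoto's parametric form. Theorem 1 does not contain the results of [1], [2], because those models have no shared entanglement.

### B. State Redistribution

Let $\psi\in A\otimes B\otimes C\otimes R$. For four unrelated positive definite states $\omega=(\omega_{AC},\omega_B,\omega_A,\omega_{BC})$, put
$$K_\theta(\omega)=\max_{\|x\|_2,\|y\|_2\le1}\Big|\langle\psi|\big(\omega_A^{-\frac\theta2}\,x\,\omega_{AC}^{-\frac{1-\theta}2}\big)\otimes\big(\omega_{BC}^{-\frac{1-\theta}2}\,y\,\omega_B^{-\frac\theta2}\big)|\psi\rangle\Big|, \tag{5}$$
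where $x:AC\to A$ and $y:B\to BC$. This is the largest singular value of an explicit matrix. Define
$$I_\theta(C\wedge R|B)=-\frac2\theta\log\inf_\omega K_\theta(\omega).$$

**Theorem 2.** *For state redistribution with one message from Alice to Bob, $\nu_\theta=\inf_\omega K_\theta(\omega)$. Consequently, the strong converse exponent at qubit rate $Q\ge0$ is*
$$G(Q)=\sup_{0<\theta<1}\theta\,\big(I_\theta(C\wedge R|B)-2Q\big). \tag{6}$$

## IV. Comparison to the Leditzky–Wilde–Datta Bound

Let $\tilde H_\alpha(\cdot|\cdot)$ be the optimized sandwiched conditional Rényi entropy. With $\alpha=1/(1+\theta)$ and $\beta=1/(1-\theta)$, the conditional entropy bound of [9] for state redistribution reads
$$-\frac1n\log P_{\rm c}^{(n)}(Q)\ge\theta\big(\tilde H_\beta(R|B)-\tilde H_\alpha(R|BC)-2Q\big). \tag{7}$$
It depends only on the joint state of Bob and the reference, so it applies with arbitrary shared entanglement. We first use it to locate $I_\theta$ among familiar quantities.

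**Proposition 3.** *The quantity $I_\theta(C\wedge R|B)$ is nonnegative, additive under tensor products, and nonincreasing in $\theta$. Moreover,*
$$\lim_{\theta\to0}I_\theta=I(C\wedge R|B),\qquad\lim_{\theta\to1}I_\theta=-\log\max_{\mathcal R}\big\|\psi_{BCR}^{1/2}\,\mathcal R(\psi_{BR})^{1/2}\big\|_1^2,$$
*where $\mathcal R$ ranges over channels from $B$ to $BC$.*

*Proof.* In Section V we show that $\theta I_\theta=-2\log\nu_\theta$ is nonnegative, additive, and concave in $\theta$. Hence $I_\theta$ is nonincreasing.

By (6), $G(Q)>0$ exactly when $2Q<\lim_{\theta\to0}I_\theta$. The exponent vanishes when $2Q>I(C\wedge R|B)$, by [3]. It is positive when $2Q<I(C\wedge R|B)$, by (7) with small $\theta$. This identifies the first limit.

By Lemma 5(d), the families in (2) may be taken to map $AC\to A$ and $B\to BC$. Let $d$ bound these dimensions. Then
$$d^{-(1-\theta)/2}N_1(a)\le N_\theta(a)\le d^{(1-\theta)/2}N_1(a).$$
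The lower bound follows by taking $\rho$ maximally mixed in (1), and the upper bound from (9) below. The same bounds relate $N_{1-\theta}(b)$ to $N_0(b)$. So $\nu_\theta$ tends to the supremum of $|\langle\psi|T|\psi\rangle|$ over $1$-steps.

In a $1$-step, $b$ is the Kraus family of a trace-nonincreasing map, and $a$ is an arbitrary contraction on the purifying systems. Uhlmann's theorem gives the second limit. ∎

Comparing the two limits recovers the Fawzi–Renner inequality [25].

**Proposition 4.** *The supremum over $\theta$ of the right side of (7) can be strictly smaller than $G(Q)$.*

*Proof.* If $A$ and $B$ are trivial, (5) has the form $\|\omega^{-(1-\theta)/2}\psi_C\,\omega'^{-(1-\theta)/2}\|$. By Hölder's inequality this is at least $\|\psi_C\|_\beta$, and that value is approached with $\omega=\omega'\propto\psi_C^\beta$. Hence $I_\theta=2H_\beta(\psi_C)$.

Now let $\psi=(\Omega_2)_{CR_1}\otimes\chi_{BR_2}$, where $\chi_B$ has two distinct nonzero eigenvalues, and let $Q<1$. Additivity gives $I_\theta=2$, so $G(Q)=2-2Q$. The right side of (7) equals
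$$\theta\big(2-2Q-H_\alpha(\chi_B)+H_\beta(\chi_B)\big).$$
This is at most $1-Q$ for $\theta\le1/2$. For $\theta\ge1/2$, the difference $H_\alpha(\chi_B)-H_\beta(\chi_B)$ is bounded away from zero. ∎

## V. Proof of the Main Theorem

### A. Basic Properties of $\theta$-Steps

For $0<\theta<1$, we call positive definite operators $\rho,\sigma$ *weights* for $(a,\theta)$ if
$$\Phi_a^*(\sigma^\theta)\le\rho^\theta,\qquad\Phi_a(\rho^{1-\theta})\le\sigma^{1-\theta}. \tag{8}$$

**Lemma 5.**

*(a) The composed family $(a'_la_k)_{l,k}$ has norm $N_\theta$ at most $N_\theta(a')N_\theta(a)$. Also $N_\theta(a^*)=N_{1-\theta}(a)$. If families $a^l$ are placed in distinct diagonal blocks, the resulting family indexed by $(k,l)$ has norm at most $\max_lN_\theta(a^l)$.*

*(b) $\|\sum_ka_k\otimes b_k\|\le N_\theta(a)N_{1-\theta}(b)$.*

*(c) Let $0<\theta<1$. If weights exist, then $N_\theta(a)\le1$. If $N_\theta(a)<1$, then weights exist. Furthermore,*
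$$N_\theta(a)\le N_0(a)^{1-\theta}N_1(a)^\theta. \tag{9}$$

*(d) Local contractions, the creation of a shared pure state, and the contraction of shared systems with a unit vector are $\theta$-steps.*

*Proof.* (a) By Hölder's inequality, $N_\theta(a)^2$ is the maximum of $\|\Phi_a(X)\|_p$ over $X\ge0$ with $\|X\|_p=1$, where $p=1/(1-\theta)$. This gives the first claim. It also gives the third, since deleting off-diagonal blocks does not increase $\|X\|_p$. The second is immediate from (1).

(b) Take unit vectors in Schmidt form, $\xi=\sum_i\sqrt{\lambda_i}|e_if_i\rangle$ and $\eta=\sum_j\sqrt{\mu_j}|e'_jf'_j\rangle$. The matrix element between them is
$$\sum_{k,i,j}\sqrt{\lambda_i^{1-\theta}\mu_j^\theta}\,\langle e_j'|a_k|e_i\rangle\cdot\sqrt{\lambda_i^\theta\mu_j^{1-\theta}}\,\langle f_j'|b_k|f_i\rangle .$$
Apply the Cauchy–Schwarz inequality.

(c) For positive definite $\rho,\sigma$, put
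$$c_0=N_0(\sigma^{\theta/2}a\rho^{-\theta/2}),\qquad c_1=N_1(\sigma^{(\theta-1)/2}a\rho^{(1-\theta)/2}).$$
For positive definite states $\tau,\tau'$, consider
$$z\mapsto\big(\tau^{z/2}\sigma^{(\theta-z)/2}a_k\,\rho^{(z-\theta)/2}\tau'^{(1-z)/2}\big)_k .$$
This function is bounded and analytic on $0\le\operatorname{Re}z\le1$. Its Hilbert–Schmidt norm is at most $c_0$ on the left boundary and at most $c_1$ on the right. The three lines theorem at $z=\theta$ gives $N_\theta(a)\le c_0^{1-\theta}c_1^\theta$. Condition (8) says that $c_0,c_1\le1$, and the choice $\rho=I$, $\sigma=I$ gives (9).

Suppose $N_\theta(a)<1$, and let $\Psi(X)=\Phi_a(X)+\delta\operatorname{tr}(X)I$. For small $\delta>0$, the maximum $c$ of $\operatorname{tr}\sigma^\theta\Psi(\rho^{1-\theta})$ over states is at most $1$. At a maximizer, the equality condition in Hölder's inequality gives $\Psi(\rho^{1-\theta})=c\sigma^{1-\theta}$ and $\Psi^*(\sigma^\theta)=c\rho^\theta$. Thus $\rho,\sigma$ are positive definite and satisfy (8).

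(d) The first claim is clear. To create $\xi$, take $a_k=\lambda_k^{(1-\theta)/2}I\otimes|e_k\rangle$ and $b_k=\lambda_k^{\theta/2}I\otimes|f_k\rangle$. Their norms equal one by the description in (a). The last claim follows by taking the adjoint of this construction for $1-\theta$. ∎

By (a), the operations in (d) can be absorbed into an adjacent step. Tensor products of weights are weights, so (c) and continuity show that a tensor product of $\theta$-steps is a $\theta$-step. By (b), $\nu_\theta\le1$.

### B. Direct Part

Call an operator **$m$-realizable** if it is a limit of operators $\langle\eta|WV|\xi\rangle$ of the following kind. The unit vectors $\xi,\eta$ belong to shared ancillas. The sender's contraction $V$ emits a message of dimension $m$, and the receiver's contraction $W$ absorbs it.

Realizable operators are contractions. They form a closed set containing $0$. This set is convex, because $V$ and $W$ can be controlled on a flag $\sum_l\sqrt{p_l}|ll\rangle$ included in both $\xi$ and $\eta$.

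If $T_j$ is $m_j$-realizable for each $j$, then protocols with these message dimensions satisfy
$$\sup P_{\rm c}\ge\|\Lambda^{1/2}T_r\cdots T_1\psi\|^2. \tag{10}$$
Indeed, extend each contraction to an isometry by adding a failure branch. The projections onto $\eta$ and onto the successful branches act on discarded systems, so omitting them can only increase $P_{\rm c}$.

For $q>0$, call $T=\sum_ka_k\otimes b_k$ **$q$-bounded** if
$$N_0(a)N_1(b)\le1,\qquad N_1(a)N_0(b)\le q,$$
where again $a$ acts at the sender.

**Lemma 6.** *If $T$ is $q$-bounded, then $(1+\sqrt{q/m})^{-2}\,T$ is $m$-realizable for every integer $m\ge1$.*

*Proof.* We use a theorem of Haagerup and Thorbjørnsen [26]. Let $c=(c_l)$ be a fixed family, and let $\Gamma_l$ be independent $d\times d$ matrices with i.i.d. centered complex Gaussian entries of variance $1/d$. Then, almost surely,
$$\limsup_{d\to\infty}\Big\|\sum_lc_l\otimes\Gamma_l\Big\|\le N_0(c)+N_1(c).$$

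We may assume $T\neq0$ and rescale so that $N_0(a)=1$. Put $\gamma=N_1(a)^2$. Then $N_1(b)\le1$ and $N_0(b)^2\le q^2/\gamma$. Choose positive integers $e,e'$. For $l=(k,h,i,i')$ with $1\le h\le m$, $1\le i\le e$ and $1\le i'\le e'$, set
$$\tilde a_l=\frac{a_k\otimes|i',h\rangle\langle i|}{\sqrt{me'}},\qquad\tilde b_l=\frac{b_k\otimes|i'\rangle\langle i,h|}{\sqrt{me}} .$$
Here $h$ labels the message. We have $N_0(\tilde a)=1$, $N_1(\tilde b)\le1$, and
$$N_1(\tilde a)^2=\frac{\gamma e}{me'},\qquad N_0(\tilde b)^2\le\frac{q^2e'}{\gamma me}.$$
Both right sides tend to $q/m$ as $e/e'\to q/\gamma$.

Let $V=\sum_l\tilde a_l\otimes\Gamma_l$ and $W=\sum_l\tilde b_l\otimes\overline{\Gamma_l}$. For suitable $e,e'$ and large $d$, their norms exceed $1+\sqrt{q/m}$ by arbitrarily little. Take $\xi=\Omega_e\otimes\Omega_d$ and $\eta=\Omega_{e'}\otimes\Omega_d$. Since
$$\langle\Omega_d|\Gamma_l\otimes\overline{\Gamma_{l'}}|\Omega_d\rangle=\tfrac1d\operatorname{tr}\Gamma_l\Gamma_{l'}^*\to\delta_{ll'},$$
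we obtain
$$\langle\eta|WV|\xi\rangle\to\sum_{k,h,i,i'}\frac{a_k\otimes b_k}{m\sqrt{ee'}}\cdot\frac1{\sqrt{ee'}}=T .$$
Normalizing $V$ and $W$ proves the lemma. ∎

*A concave achievable bound.* For $Q\in\mathbb R^r$, with negative coordinates allowed, let $v_n(Q)$ be the supremum of
$$\big\|(\Lambda^{1/2})^{\otimes n}\,T_r\cdots T_1\psi^{\otimes n}\big\|$$
over $2^{nQ_j}$-bounded operators $T_j$. The norms $N_0,N_1$ are multiplicative under tensor products, so
$$v_{n+n'}\Big(\frac{nQ+n'Q'}{n+n'}\Big)\ge v_n(Q)\,v_{n'}(Q').$$
Hence $g(Q)=\lim_n\frac1n\log v_n(Q)=\sup_n\frac1n\log v_n(Q)$ exists and is midpoint concave.

We have $g\le0$ by Lemma 5(b). Preparing maximally mixed outputs shows that $g(0)>-\infty$. The function $g$ is nondecreasing. If $T$ is $q$-bounded and $0<\lambda\le1$, then $\lambda T$ is $\lambda q$-bounded. So decreasing one coordinate by $\delta$ decreases $g$ by at most $\delta$. Thus $g$ is finite, continuous and concave, with all supergradients in $[0,1]^r$.

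For $Q\ge0$, apply Lemma 6 with $m_j=\lfloor2^{nQ_j}\rfloor$. By (10),
$$P^{(n)}_{\rm c}(Q)\ge(1+\sqrt2)^{-4r}\,v_n(Q)^2 .$$
It remains to prove $-2g(Q)\le F(Q|\mathcal P)$.

*The Legendre transform.* Let $g^*(\theta)=\sup_{Q'\in\mathbb R^r}\{g(Q')-\theta\cdot Q'\}$, which is convex. We claim that for $\theta\in(0,1)^r$,
$$\log\nu_\theta(\mathcal P)\le g^*(\theta)\le\sup_n\frac1n\log\nu_\theta(\mathcal P^{\otimes n})\le0. \tag{11}$$
By (9), a $q$-bounded operator is $q^{\theta_j}$ times a $\theta_j$-step. This proves the second inequality.

For the first, fix steps $T_1,\dots,T_r$ giving a value $v>0$ in (2). After an arbitrarily small rescaling, all their families have weights. Consider round $j$, and let $\rho,\sigma$ be weights for its sender's family $a$. Let $\Pi,\Pi'$ be spectral projections of $\rho^{\otimes n},\sigma^{\otimes n}$ with eigenvalues $\lambda,\mu$, and put $\kappa=\sqrt{\mu/\lambda}$. The tensor powers of (8) give
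$$N_0(\Pi'a^{\otimes n}\Pi)\le\kappa^{-\theta_j},\qquad N_1(\Pi'a^{\otimes n}\Pi)\le\kappa^{1-\theta_j}.$$
Likewise, each spectral piece of $b^{\otimes n}$ has $N_0\le\kappa'^{-(1-\theta_j)}$ and $N_1\le\kappa'^{\theta_j}$ for some $\kappa'>0$.

A tensor power has polynomially many distinct eigenvalues. Therefore $T_j^{\otimes n}$ is a sum of polynomially many terms, each of which is $q^{-\theta_j}$ times a $q$-bounded operator, with $q=\kappa/\kappa'$. By the triangle inequality, some choice of one term per round has value at least $v^n/\mathrm{poly}(n)$. Writing its parameters as $q_j=2^{nQ_j'}$, we get
$$g^*(\theta)\ge\frac1n\log v_n(Q')-\theta\cdot Q'\ge\log v-O\Big(\frac{\log n}n\Big).$$
This proves (11).

Finally, let $\theta^0$ be a supergradient of $g$ at $Q$, so that $g(Q)=g^*(\theta^0)+\theta^0\cdot Q$. For $0<\delta<1$, the point $\theta^\delta=(1-\delta)\theta^0+\delta(\frac12,\dots,\frac12)$ lies in the open cube. By (11) and convexity,
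$$-\tfrac12F(Q|\mathcal P)\le g^*(\theta^\delta)+\theta^\delta\cdot Q\le(1-\delta)g^*(\theta^0)+\theta^\delta\cdot Q .$$
Letting $\delta\to0$ completes the direct part.

### C. Converse Part

Take a protocol for $\mathcal P^{\otimes n}$, and purify its shared state and its operations. In round $j$, the sender applies an isometry $\sum_{k=1}^{m_j}a_k\otimes|k\rangle$, and the receiver stores the message using $b_k=I\otimes|k\rangle$. Then
$$N_0(a)=N_1(b)=1,\qquad N_1(a)\le\sqrt{m_j},\qquad N_0(b)=\sqrt{m_j}.$$
By (9), the round is $m_j^{\theta_j}$ times a $\theta_j$-step. The shared state and the final local isometries are absorbed using Lemma 5(d). Hence
$$P^{(n)}_{\rm c}(Q)\le2^{2n\theta\cdot Q}\,\nu_\theta(\mathcal P^{\otimes n})^2 .$$
It remains to show that $\nu_\theta$ is multiplicative.

We need one known duality. For $t\in[0,1]^s$ and a scalar array $x$ indexed by $K_1\times\dots\times K_s$, put
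$$|x|_t=\inf\Big\{\prod_{j=1}^sN_{t_j}(x^{(j)})\ :\ x(k_1,\dots,k_s)=x^{(s)}_{k_s}\cdots x^{(1)}_{k_1}\Big\}.$$
Here $x^{(1)}$ is a family of column vectors, $x^{(s)}$ is a family of row vectors, and the other families consist of matrices of compatible sizes.

**Lemma 7** ([22], [27]). *The functions $|\cdot|_t$ and $|\cdot|_{1-t}$ are norms, and they are dual to each other under $\langle x,y\rangle=\sum_kx(k)y(k)$.*

This combines two published facts. First, the $N_\theta$ are the matrix norms of the complex interpolation space $E_\theta$ between column and row Hilbert space, and the operator space dual of $E_\theta$ is $E_{1-\theta}$ [22]. Thus $|\cdot|_t$ is the norm of the Haagerup tensor product $E_{t_s}\otimes_h\dots\otimes_hE_{t_1}$. Second, $(E\otimes_hE')^*=E^*\otimes_hE'^*$ completely isometrically for finite-dimensional operator spaces [27].

**Proposition 8.** *If $\mathcal P_1$ and $\mathcal P_2$ are both conversion problems or both decoding problems, then*
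$$\nu_\theta(\mathcal P_1\otimes\mathcal P_2)=\nu_\theta(\mathcal P_1)\,\nu_\theta(\mathcal P_2).$$

*Proof.* Tensoring steps gives "$\ge$". We prove "$\le$", first for conversion problems.

*Step 1: chains.* Put $t_j=\theta_j$ if Alice sends in round $j$, and $t_j=1-\theta_j$ otherwise. Let $s=r+1$ and $t_s=t_r$. From now on, $a$ always denotes Alice's families and $b$ denotes Bob's.

A *chain* consists of families $a^{(1)},\dots,a^{(s)}$ leading from $A$ to $A'$ and families $b^{(1)},\dots,b^{(s)}$ leading from $B$ to $B'$. The families $a^{(j)}$ and $b^{(j)}$ have the same index set $K_j$. We require $N_{t_j}(a^{(j)})\le1$ and $N_{1-t_j}(b^{(j)})\le1$ for $1<j<s$. The four end families are unrestricted.

For $k=(k_1,\dots,k_s)$, write $a_k=a^{(s)}_{k_s}\cdots a^{(1)}_{k_1}$, and define $b_k$ likewise. The *value* of the chain is
$$\sum_kM(a_k,b_k),\qquad\text{where } M(x,y)=\langle\varphi|x\otimes y|\psi\rangle .$$
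Then $\nu=\nu_\theta(\mathcal P)$ is the supremum of the modulus of the value over chains whose end families also have norm at most one. Indeed, step $s$ can contract the discarded systems with a unit vector, and conversely it can be merged into step $r$.

Put
$$(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=\tfrac12(1-t_1,\ t_1,\ t_s,\ 1-t_s),$$
$$(\Psi_1,\Psi_2,\Psi_3,\Psi_4)=(\Phi_{a^{(1)}},\ \Phi_{b^{(1)}},\ \Phi^*_{a^{(s)}},\ \Phi^*_{b^{(s)}}).$$
For states $\rho_1,\dots,\rho_4$ on $A,B,A',B'$, define
$$u_i(\rho_i)=\operatorname{tr}\big[\Psi_i(\rho_i^{2\alpha_i})^{1/(2\alpha_i)}\big].$$
The norm of the $i$th end family is $\max_{\rho_i}u_i(\rho_i)^{\alpha_i}$. Since $\sum_i\alpha_i=1$, the weighted arithmetic–geometric mean inequality shows that
$$f(\rho_1,\dots,\rho_4)=\nu\sum_i\alpha_iu_i(\rho_i)-\operatorname{Re}\sum_kM(a_k,b_k) \tag{12}$$
has a nonnegative maximum for every chain.

*Step 2: states that work for all chains.* Each $u_i$ is concave. Indeed, with $\beta=2\alpha_i\in(0,1)$, Young's inequality gives
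$$\beta\,u_i(\rho)=\max_{X\ge0}\big\{\operatorname{tr}X^{1-\beta}\Psi_i(\rho^\beta)-(1-\beta)\operatorname{tr}X\big\},$$
and the expression in braces is jointly concave in $(X,\rho)$ by Lieb's theorem [28].

The functions (12) form a convex cone. Multiplying the $i$th end family by $\lambda^{\alpha_i}$, for each $i$, multiplies $f$ by $\lambda$. To add two functions, take the disjoint union of the index sets and the direct sum of the intermediate spaces at every stage. The middle families remain admissible by Lemma 5(a), and the functions $u_i$ add. The values also add, because products that mix the two chains vanish.

The minimax theorem [29] therefore gives states $\rho_1,\dots,\rho_4$ at which every function (12) is nonnegative. Mix each with weight $\delta$ of the maximally mixed state. By concavity and nonnegativity, each $u_i$ retains at least a fraction $1-\delta$ of its value. Rescaling the end families so that $u_i(\rho_i)=1$ now gives the following. For every $\nu'>\nu$, there are positive definite states $\rho_i$ such that all chains satisfy
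$$\Big|\sum_kM(a_k,b_k)\Big|\le\nu'\prod_iu_i(\rho_i)^{\alpha_i}. \tag{13}$$

*Step 3: tensorization.* Define a linear map $\mathcal L$ between matrix spaces by
$$\langle\mathcal Lx,y\rangle=M\big(\rho_3^{-\alpha_3}x\rho_1^{-\alpha_1},\ \rho_4^{-\alpha_4}y\rho_2^{-\alpha_2}\big).$$
Regard an array of matrices $(x_k)$ as a scalar array with $s$ indices, by joining the column index to $k_1$ and the row index to $k_s$.

Factorizations of this scalar array correspond to factorizations of $a_k=\rho_3^{-\alpha_3}x_k\rho_1^{-\alpha_1}$ into families. The first scalar factor consists of the columns of the matrices $a^{(1)}_{k_1}\rho_1^{\alpha_1}$. Its norm $N_{t_1}$ is
$$\|\Psi_1(\rho_1^{2\alpha_1})\|_{1/(2\alpha_1)}^{1/2}=u_1(\rho_1)^{\alpha_1}.$$
The other three ends behave in the same way. Hence (13) implies
$$\Big|\sum_k\langle\mathcal Lx_k,y_k\rangle\Big|\le\nu'\,|x|_t\,|y|_{1-t}. \tag{14}$$
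By Lemma 7,
$$|(\mathcal Lx_k)_k|_t\le\nu'\,|(x_k)_k|_t\qquad\text{for all index sets }K_1,\dots,K_s. \tag{15}$$

Carry out this construction for $\mathcal P_1$ and $\mathcal P_2$. This gives maps $\mathcal L_1,\mathcal L_2$, constants $\nu_1',\nu_2'$, and states $\rho_i,\rho_i'$. Take a chain for the product problem with all norms at most one, and put
$$x_k=(\rho_3\otimes\rho_3')^{\alpha_3}a_k(\rho_1\otimes\rho_1')^{\alpha_1},\qquad y_k=(\rho_4\otimes\rho_4')^{\alpha_4}b_k(\rho_2\otimes\rho_2')^{\alpha_2}.$$
Then $|x|_t\le1$ and $|y|_{1-t}\le1$, and the value of the chain is $\langle(\mathcal L_1\otimes\mathcal L_2)x,y\rangle$.

The matrix indices of the second problem can be regarded as parts of $k_1$ and $k_s$. So (15) applies to $\mathcal L_1\otimes\mathrm{id}$. For the same reason it then applies to $\mathrm{id}\otimes\mathcal L_2$. By Lemma 7, the value has modulus at most $\nu_1'\nu_2'$, as required.

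*Step 4: decoding problems.* Set $t_s=1$ instead. Let Alice's chain end in a space $S$ with basis labelled by the basis vectors $|h\rangle$ of $B'\otimes R$. For $x:A\to S$ and $y:B\to B'$, put
$$M(x,y)=\sum_h\langle h|\Lambda^{1/2}\big((\langle h|x)\otimes y\big)|\psi\rangle .$$
This form is again multiplicative under tensor products of problems. Require $N_0(b^{(s)})\le1$ in every chain. Let $u_3=\sum_{k_s}\|a^{(s)}_{k_s}\|_2^2$, which is the squared norm $N_1$ of the family of rows of $a^{(s)}$.

The family $b^{(s)}$ is a contraction into $B'\otimes E_B$, where $k_s$ labels a basis of $E_B$. A family $a^{(s)}$ with $u_3\le1$ is a vector of norm at most one in $E_A\otimes E_B\otimes S$. Maximizing the value over this vector gives the norm in (2). So $\nu$ is again the supremum over normalized chains.

Steps 1–3 now apply with $\alpha_3=\frac12$, with the constant function $u_3$, and without $u_4$. The factors $\rho_3^{\pm\alpha_3}$ and $\rho_4^{\pm\alpha_4}$ are replaced by identities. The constraint on $b^{(s)}$ is preserved when two chains are added, because $\Phi^*_{b^{(s)}}(I)$ is then block diagonal. ∎

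This completes the proof of Theorem 1. Proposition 8 and (11) also give $\log\nu_\theta=g^*(\theta)$, so $\log\nu_\theta$ is convex in $\theta$.

### D. Removing the Auxiliary Systems

We now prove Theorem 2. By Lemma 5(d), it suffices to consider families $a:AC\to A$ and $b:B\to BC$. Put
$$x_k=\omega_A^{\theta/2}a_k\,\omega_{AC}^{(1-\theta)/2},\qquad y_k=\omega_{BC}^{(1-\theta)/2}b_k\,\omega_B^{\theta/2}.$$
By the Cauchy–Schwarz inequality and (1),
$$\Big|\sum_kM(a_k,b_k)\Big|\le K_\theta(\omega)\sum_k\|x_k\|_2\|y_k\|_2\le K_\theta(\omega)\,N_\theta(a)N_{1-\theta}(b).$$
Hence $\nu_\theta\le K_\theta(\omega)$ for every $\omega$.

Conversely, apply (14) with $t=(\theta,\theta)$ to single matrices $x,y$. Let $x=UD$ be the polar decomposition, and factor it as $(UD^\theta)(D^{1-\theta})$. The columns of the right factor have norm $N_\theta=\|x\|_2^{1-\theta}$. The rows of the left factor have norm $N_\theta=\|x\|_2^\theta$. Thus $|x|_t\le\|x\|_2$, and likewise $|y|_{1-t}\le\|y\|_2$.

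So $K_\theta(\rho_1,\rho_2,\rho_3,\rho_4)\le\nu'$, where $\nu'>\nu_\theta$ was arbitrary. Equation (6) now follows from Theorem 1. ∎

## VI. Application to Quantum Communication Complexity

### A. The Direct Product Problem

Suppose one instance of a problem needs a certain amount of communication. A strong direct product theorem says that a protocol for $n$ instances, using much less than $n$ times that amount, succeeds with exponentially small probability. The constants must not depend on the size of the problem. In view of Theorem 1, it suffices to compare $\nu_\theta$ with actual protocols for one instance.

### B. Direct Products and $\theta$-Steps

**Lemma 9.** *There is an absolute constant $c_0\ge1$ with the following property. For $0<\theta\le\frac12$ and every integer $\ell\ge1$, each $\theta$-step is within $c_0(\theta+2^{-\theta\ell/4})$, in operator norm, of a $2^\ell$-realizable operator.*

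*Proof.* Let $T=\sum_ka_k\otimes b_k$, with $a$ at the sender. After multiplying $T$ by $1-\theta$, we may assume that both families have weights.

*Step 1: a Laurent expansion.* Round the eigenvalues of the weights down to powers of $2$. The rounded weights of $a$ satisfy
$$\Phi_a^*(\sigma^\theta)\le2^\theta\rho^\theta,\qquad\Phi_a(\rho^{1-\theta})\le2\sigma^{1-\theta}.$$
Let $\Pi_i,\Pi_i'$ be the spectral projections of $\rho,\sigma$ for the eigenvalue $2^i$. For $s\in\mathbb Z$, put $a^s=\sum_i\Pi'_{i+s}a\Pi_i$, and define $b^s$ in the same way from the weights of $b$. Set
$$v^s=2^{\theta s/2}a^s,\quad w^s=2^{-\theta s/2}b^s,\quad v(z)=\sum_sz^sv^s,\quad w(z)=\sum_sz^sw^s .$$
Changing the phase of $z$ multiplies these families by unitaries on the left and right. Hence, for $|z|=1$, the rounded inequalities give
$$N_0(v(z))^2\le2^\theta,\quad N_1(w(z))^2\le2^\theta,\quad N_1(v(z/\sqrt2))^2\le2,\quad N_0(w(\sqrt2z))^2\le2. \tag{16}$$

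Write $\sum_kv_k(z)\otimes w_k(1/z)=\sum_uz^uS_u$. At $z=\zeta:=2^{-\theta/2}$, this equals $T$. On the circle $|z|=1/\sqrt2$ its norm is at most $2$, by (16) and Lemma 5(b). Therefore $\|S_u\|\le2^{1+u/2}$, and
$$\Big\|T-\sum_u\zeta^{|u|}S_u\Big\|\le\sum_{j\ge1}\big(2^{\theta j/2}-2^{-\theta j/2}\big)2^{1-j/2}=O(\theta). \tag{17}$$

The numbers $p_L=L(1-\zeta)^2\zeta^{L-1}$, $L\ge1$, form a probability distribution, and $\zeta^{|u|}=\sum_Lp_L(1-|u|/L)^+$. Thus
$$\sum_u\zeta^{|u|}S_u=\sum_Lp_LD_L,\qquad D_L=\sum_u\Big(1-\frac{|u|}L\Big)^+S_u .$$

*Step 2: realizing $D_L$.* For $e\in\mathbb Z$, let $v^{[e]}=\sum_{s=e}^{e+L-1}v^s$, and define $w^{[e]}$ likewise. Counting the windows that contain two given integers gives
$$D_L=\frac1L\sum_{e,k}v_k^{[e]}\otimes w_k^{[e]}.$$
Averaging the first two bounds in (16) against the Fejér kernel gives
$$\frac1L\sum_{e,k}v_k^{[e]*}v_k^{[e]}\le2^\theta I,\qquad\frac1L\sum_{e,k}w_k^{[e]}w_k^{[e]*}\le2^\theta I. \tag{18}$$
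In particular, $\|D_L\|\le2^\theta$. Next apply the operator Cauchy–Schwarz inequality within each window, and average the last two bounds in (16) uniformly over $|z|=1$. This gives
$$\begin{aligned}\frac1L\sum_{e,k}2^{-e}v_k^{[e]}v_k^{[e]*}&\le2^L\sum_{s,k}2^{-s}v_k^sv_k^{s*}\le2^{L+1}I,\\ \frac1L\sum_{e,k}2^{e}w_k^{[e]*}w_k^{[e]}&\le2\sum_{s,k}2^sw_k^{s*}w_k^s\le4I .\end{aligned}\tag{19}$$

We supply the factors $2^{\pm e}$ by changing the amount of shared entanglement. Give each terminal an ancilla $\bigoplus_{h=1}^H\mathbb C^{2^h}$ with basis $|h,i\rangle$. For $1\le h,h+e\le H$, define
$$\tilde a_{k,e,h,i,i'}=\frac{v_k^{[e]}\otimes|h+e,i'\rangle\langle h,i|}{\sqrt{L\,2^{h+e}}},\qquad\tilde b_{k,e,h,i,i'}=\frac{w_k^{[e]}\otimes|h+e,i'\rangle\langle h,i|}{\sqrt{L\,2^h}} .$$
By (18) and (19),
$$N_0(\tilde a)^2\le2^\theta,\quad N_1(\tilde b)^2\le2^\theta,\quad N_1(\tilde a)^2\le2^{L+1},\quad N_0(\tilde b)^2\le4 .$$
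So $2^{-\theta}\sum\tilde a\otimes\tilde b$ is $2^{(L+3)/2}$-bounded.

Let $\xi_H=H^{-1/2}\sum_h\Omega_{2^h}$, where $\Omega_{2^h}$ lies in the $h$th summand at both terminals. Then
$$\langle\xi_H|\sum\tilde a\otimes\tilde b\,|\xi_H\rangle=\frac1L\sum_{e,k}\Big(1-\frac{|e|}H\Big)^+v_k^{[e]}\otimes w_k^{[e]},$$
which tends to $D_L$ as $H\to\infty$. By Lemma 6, $\kappa D_L$ is $2^\ell$-realizable for all $L\le\ell$, where $\kappa=2^{-\theta}(1+2^{1-\ell/4})^{-2}$.

*Step 3: truncation.* By convexity, $\kappa\sum_{L\le\ell}p_LD_L$ is $2^\ell$-realizable. We have $1-\kappa=O(\theta+2^{-\ell/4})$ and
$$\sum_{L>\ell}p_L=\zeta^\ell\big(1+\ell(1-\zeta)\big)\le2^{-\theta\ell/2}(1+\theta\ell)=O(2^{-\theta\ell/4}).$$
Together with (17), this proves the lemma. ∎

**Theorem 10.** *There is an absolute constant $c>0$ with the following property. Let $\mathcal P$ be a conversion or decoding problem, let $0<\varepsilon<1$, and let $\ell\ge\frac r{c\varepsilon}\log\frac{2r}\varepsilon$ be an integer. Suppose that every $r$-round protocol for $\mathcal P$ with at most $\ell$ qubits per message has $P_{\rm c}\le1-\varepsilon$. Then, for every $n$, every $r$-round protocol for $\mathcal P^{\otimes n}$ with at most*
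$$\frac{c\,\varepsilon\,\ell\,n}{\log(2r/\varepsilon)}$$
*qubits in total has $P_{\rm c}\le2^{-\varepsilon n/2}$.*

*Proof.* Use the same parameter $\theta=\frac4\ell\log\frac{16c_0r}\varepsilon$ in every round. Then $c_0r2^{-\theta\ell/4}=\varepsilon/16$. For small enough $c$, we also have $c_0r\theta\le\varepsilon/16$, and the total number of qubits is at most $n\varepsilon/(8\theta)$.

Replace each step in (2) by the realizable operator from Lemma 9. All these operators are contractions, so the errors add. By (10),
$$\nu_\theta(\mathcal P)\le\sqrt{1-\varepsilon}+\frac\varepsilon8\le1-\frac{3\varepsilon}8\le2^{-3\varepsilon/8}.$$
Theorem 1 now gives $P_{\rm c}\le2^{n\varepsilon/4}\,2^{-3n\varepsilon/4}$. ∎

Let $\mathrm Q^r(f)$ be the least total number of qubits in an entanglement-assisted $r$-round protocol whose output at Bob satisfies the relation $f$ with probability at least $2/3$ on every input.

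**Corollary 11.** *There are absolute constants $c_1,c_2>0$ such that the following holds whenever $c_1r^2\log(2r)\le\mathrm Q^r(f)<\infty$. Every entanglement-assisted $r$-round protocol that solves $n$ instances of $f$ with worst-case success probability greater than $2^{-n/6}$ uses at least*
$$\frac{c_2\,n\,\mathrm Q^r(f)}{r\log(2r)}$$
*qubits.*

*Proof.* Let $\ell=\lceil\mathrm Q^r(f)/r\rceil-1$. No protocol with $\ell$-qubit messages has worst-case success probability $2/3$ or more. Such protocols can be mixed using shared randomness. By the minimax theorem, there is an input distribution under which all of them have $P_{\rm c}\le2/3$. Apply Theorem 10 with $\varepsilon=1/3$. ∎

## VII. Conclusion

We determined the strong converse exponent of entanglement-assisted conversion and decoding problems between two terminals, for any number of rounds. The role of the soft Markov constraint is played by an interpolation between the two directions in which a message can travel. This yields a finite-dimensional formula for state redistribution and a strong direct product theorem for bounded-round quantum communication.

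Some questions remain. Outside one-round conversion, we have no bound on the dimensions in (2), and we have not identified the zero set of $F$ with the quantum information cost region. Our multiplicativity argument also does not cover general tests on the outputs of both terminals, a setting that includes the parallel repetition of entangled games.
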